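\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conj}{Massey vanishing conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\B}{\mathrm B}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{The Massey vanishing conjecture fails at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

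\begin{abstract}
Min\'a\v c and T\^an conjectured that every defined Massey product of at least three degree one classes in the mod $p$ Galois cohomology of a field contains zero. We disprove this for every prime $p$. For odd $p$ we construct a fourfold Massey product that is defined and does not contain zero. Such examples exist in every characteristic other than $p$, and over function fields of complex surfaces. For $p=2$ we construct a fivefold example. In both cases the length of the product is the smallest possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field with absolute Galois group $\Pi_F$, and let $p$ be a prime. The Massey product of $\chi_1,\dots,\chi_n\in H^1(F,\F_p)$ is a subset $\ang{\chi_1,\dots,\chi_n}\subset H^2(F,\F_p)$. It is \emph{defined} if it is non-empty, and it \emph{vanishes} if it contains $0$. Following work of Hopkins and Wickelgren \cite{HoW}, Min\'a\v c and T\^an \cite{MT1,MT2} proposed the following restriction on absolute Galois groups.

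\begin{conj}
For every field $F$, every prime $p$ and every $n\ge3$, a Massey product of $n$ classes in $H^1(F,\F_p)$ vanishes whenever it is defined.
\end{conj}

\subsection*{Previous results}
Over arbitrary fields the conjecture was known in two cases:
\begin{itemize}
\item $n=3$ and all $p$, by Matzri, Efrat--Matzri and Min\'a\v c--T\^an \cite{Ma,EM,MT3};
\item $n=4$ and $p=2$, by Merkurjev--Scavia \cite{MS1}.
\end{itemize}
For all $n$ and $p$ it was proved for number fields by Harpaz--Wittenberg \cite{HW}. It was also proved for fields of virtual cohomological dimension at most one by P\'al--Szab\'o \cite{PS}, and for Galois groups of elementary type by Quadrelli \cite{Q}.

Stronger properties were known to fail. Formality of the Galois cochain algebra would imply the conjecture, but Positselski \cite{Po} showed that it fails for some local fields. P\'al and Quick \cite{PQ1,PQ2} determined the order at which formality fails for Demushkin groups. Harpaz--Wittenberg \cite[Example A.15]{GMT} for $p=2$, and Merkurjev--Scavia \cite{MS2} for all $p$, found fourfold products that are \emph{not defined} although the neighbouring cup products vanish. None of these examples contradicts the conjecture itself, which has remained open; see the recent accounts in \cite{Sc,PQ2}.

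\subsection*{New results}

\begin{thmx}\label{A}
Let $p$ be an odd prime and $k_0$ a field of characteristic different from $p$. There are a finitely generated extension $F/k_0$ and classes $\chi_1,\dots,\chi_4\in H^1(F,\F_p)$ such that $\ang{\chi_1,\chi_2,\chi_3,\chi_4}$ is defined and does not vanish.
\end{thmx}

\begin{thmx}\label{B}
For $k_0=\C$, the field $F$ in Theorem \ref{A} can be taken to be the function field of a surface.
\end{thmx}

\begin{thmx}\label{C}
There are a finitely generated extension $F/\C$ and classes $\chi_1,\dots,\chi_5\in H^1(F,\F_2)$ such that $\ang{\chi_1,\dots,\chi_5}$ is defined and does not vanish.
\end{thmx}

Together with the results quoted above, this shows that the least $n$ for which the conjecture fails is $4$ when $p$ is odd and $5$ when $p=2$. The fields in Theorem \ref{B} contain all roots of unity and have cohomological dimension $2$, the smallest possible for a counterexample. We do not decide whether the conjecture fails for each larger $n$.

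\subsection*{Method}
A vanishing Massey product over a function field gives a unitriangular Galois representation. Its inertia groups along divisors are subject to two constraints. Locally, they commute with the decomposition groups. Globally, they must account for a certain cohomology class on the variety (Lemma \ref{ram}). We construct varieties on which the two constraints are incompatible. For odd $p$ this takes only Sections \ref{sec:ram} and \ref{sec:odd}. For $p=2$ the global constraint forces a ramification divisor of one particular type, and we apply the argument a second time on that divisor.

The quotient $U/U^3$ used below plays a central role in \cite{HW}. Writing generically trivial classes as sums of corestrictions is in the spirit of \cite{MS3}. The first stage of the construction for odd $p$ is the example of \cite{MS2}, for which we give a short proof.

\section{Ramification of unitriangular representations}\label{sec:ram}

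Let $U\subset \mathrm{GL}_{n+1}(\F_p)$ be the upper unitriangular group. Write $E_{ij}$ for the matrix units, $u_{ij}=1+E_{ij}$, and $[m,m']=mm'm^{-1}m'^{-1}$. Let $U^r$ be the subgroup of matrices whose first $r$ superdiagonals vanish. Put
\[
\overline U=U/\ang{u_{1,n+1}},\qquad A=U/U^1=\F_p^n,\qquad W=U^1/U^3 .
\]
We denote the coordinates $m_{12},m_{23},m_{34},m_{45},m_{56}$ on $A$ by $a,b,c,d,e$, the last only when $n=5$. The same letters denote the degree one classes obtained from them by pullback.

We use Dwyer's theorem \cite{Dw}, in the form of \cite[\S2.3]{MS2}. Let $\chi=(\chi_1,\dots,\chi_n)\colon\Pi_F\to A$. \emph{The Massey product is defined if and only if $\chi$ lifts to $\overline U$, and it vanishes if and only if $\chi$ lifts to $U$.} All lifts are continuous homomorphisms.

The group $W$ is an $\F_p$-vector space with basis $E_{i,i+2},E_{i,i+3}$, via $1+w\mapsto w$. The conjugation action of $A$ on it is
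\begin{equation}\label{actW}
m\cdot w=w+\sum_i\bigl(m_{i,i+1}w_{i+1,i+3}-m_{i+2,i+3}w_{i,i+2}\bigr)E_{i,i+3}.
\end{equation}

Let $X$ be a smooth integral variety over a field $k$ that contains a primitive $p$-th root of unity, and identify $\mu_p$ with $\F_p$. A homomorphism $\chi\colon\pi_1(X)\to A$ defines an $A$-torsor $\widetilde X\to X$ and turns $A$-modules into \'etale sheaves. For a subgroup $H\subset A$ put $X_H=\widetilde X/H$. For a finite $\F_p[A]$-module $M$, an element $w\in M^H$ and $\cL\in\Pic X_H$, put
\[
\{H,w,\cL\}=\cor_{X_H/X}\bigl(w\cup c_1(\cL)\bigr)\in H^2(X,M).
\]
If $H\subset H'$ and $w\in M^{H'}$, the projection formula gives
\begin{equation}\label{enlarge}
\{H,w,\cL\}=\{H',w,\Nm_{X_H/X_{H'}}\cL\}.
\end{equation}
For each prime divisor $D\subset X$, extend its valuation to a separable closure of $k(X)$. Let $I_D\subset\Pi_D\subset\Pi_{k(X)}$ be the inertia and decomposition groups, and put $H_D=\chi(\Pi_D)$. The maximal pro-$p$ quotient of $I_D$ is $\Z_p(1)$. So for every homomorphism $\rho$ from $\Pi_{k(X)}$ to a finite $p$-group, $\rho(I_D)$ is cyclic, and
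\begin{equation}\label{central}
\text{$\rho(I_D)$ is central in $\rho(\Pi_D)$ if $k$ contains the roots of unity of order $|\rho(I_D)|$.}
\end{equation}

In these definitions, and in the next lemma, $A$ may be any finite abelian $p$-group.

\begin{lemma}\label{ram}
Let $1\to M\to E\to A\to1$ be a group extension, with class $[E]\in H^2(A,M)$. Suppose that $\rho\colon\Pi_{k(X)}\to E$ lifts $\chi$. Then
\[
\chi^*[E]=\sum_D\{H_D,w_D,\cO(D')\}\quad\text{in }H^2(X,M).
\]
Here $D$ runs over the prime divisors at which $\rho$ is ramified, $w_D\in M^{H_D}$ is a generator of $\rho(I_D)$, and $D'\subset X_{H_D}$ is a prime divisor mapping birationally onto $D$.
\end{lemma}

\begin{proof}
Since $\chi$ is unramified, $\rho(I_D)\subset M$. By purity, removing a closed subset of codimension at least $2$ does not change $H^2(X,M)$. So we may assume that the ramified divisors are regular and disjoint, with union $R$, and that $\rho$ factors through $\pi_1(X\setminus R)$.

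The class $\chi^*[E]$ is the class of the gerbe of lifts of $\chi$ to $E$, and $\rho$ trivializes this gerbe outside $R$. This lifts the class to
\[
H^2_R(X,M)=\bigoplus_D H^0(D,M)=\bigoplus_D M^{H_D}.
\]
The component at $D$ can be computed over the strict henselization of $X$ at the generic point of $D$, whose fraction field has absolute Galois group $I_D$. There $\chi$ is trivial, and the trivial lift trivializes the gerbe. The component is therefore, up to sign, the residue of $\rho|_{I_D}\in H^1(I_D,M)$. This is a generator $w_D$ of $\rho(I_D)$.

Let $D'$ be the divisor of $X_{H_D}$ determined by the chosen valuation. It has degree one over $D$. Exactly one sheet of $X_{H_D}$ over the strict henselization meets $D'$, so the class with supports $\cor(w_D\cup\mathrm{cl}(D'))\in H^2_D(X,M)$ also has component $w_D$. Now sum over $D$ and forget the supports.
\end{proof}

We write $o(X)\in H^2(X,W)$ for the pullback by $\chi$ of the class of
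\[
1\to W\to U/U^3\to A\to1 .
\]

\section{Odd primes: proof of Theorem \ref{A}}\label{sec:odd}

In this section $p$ is odd and $n=4$, so $\overline U=U/U^3$. Formula \eqref{actW} reads
\begin{equation}\label{act4}
m\cdot w=w+(aw_{24}-cw_{13})E_{14}+(bw_{35}-dw_{24})E_{25}.
\end{equation}

\subsection{An obstruction to vanishing}
For $0\ne w\in W$ define a subgroup $H(w)\subset A$ that fixes $w$, as follows.
\begin{enumerate}
\item[(I)] If $(w_{13},w_{24},w_{35})\ne0$, let $H(w)$ be the stabilizer of $w$. It is the common kernel of $aw_{24}-cw_{13}$ and $bw_{35}-dw_{24}$.
\item[(II)] If $w=w_{14}E_{14}+w_{25}E_{25}$, let $H(w)$ be the kernel of $aw_{25}-dw_{14}$.
\end{enumerate}
Let $\cN(X)\subset H^2(X,W)$ be the subgroup generated by all classes $\{H(w),w,\cL\}$.

\begin{proposition}\label{obstr}
If $\chi$ lifts to $U$ over $k(X)$, then $o(X)\in\cN(X)$.
\end{proposition}

\begin{proof}
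Let $\rho$ be a lift, and apply Lemma \ref{ram} to $\rho$ modulo $U^3$. By \eqref{enlarge} it suffices to show that $H_D\subset H(w)$ for $w=w_D$. In case (I) this holds because $H_D$ fixes $w$.

In case (II) choose $1+x\in\rho(I_D)$ above $w$. The group $U^1$ has exponent $p$, since $(u-1)^3=0$ for all $u\in U^1$. By \eqref{central}, $x$ commutes with every $m\in\rho(\Pi_D)$. The $(1,5)$ entry of $mx-xm$ is $a(m)w_{25}-d(m)w_{14}$. Hence $H_D\subset H(w)$.
\end{proof}

\begin{lemma}\label{adm}
Let $0\neq w\in W$ and $H=H(w)$.
\begin{enumerate}
\item We have $\sum_{m\in A/H}m\cdot w=0$.
\item If $n_1,n_2\in\F_p$ and the three forms $n_1c$, $n_1a-n_2d$, $n_2b$ vanish on $H$, then $n_1=n_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In case (II) the sum is $pw=0$. In case (I) it is, by \eqref{act4}, the sum of the points of an affine subspace of positive dimension. Such a sum is zero because $p$ is odd.

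(2) The space $H^\perp$ of forms vanishing on $H$ has dimension at most $2$. If the dimension is $2$, then $H^\perp$ is the sum of a line in $\ang{a,c}$ and a line in $\ang{b,d}$. If exactly one $n_i$ were nonzero, $H^\perp$ would contain $\ang{a,c}$ or $\ang{b,d}$. If both were nonzero, it would have dimension at least $3$.
\end{proof}

\subsection{Severi--Brauer varieties}
We need two standard facts. Let $X=X_1\times\dots\times X_r$ be a product of Severi--Brauer varieties of positive dimension over $k$, with classes $\theta_i\in\Br k$. First, the geometric multidegree gives an identification
\begin{equation}\label{pic}
\Pic X=\Bigl\{(n_i)\in\Z^r:\ \sum n_i\theta_i=0\Bigr\};
\end{equation}
see \cite[\S5.4]{GS}. Second, for every finite $\F_p[\Pi_k]$-module $M$,
\begin{equation}\label{inj}
H^2(k,M)\to H^2(X,M)\quad\text{is injective.}
\end{equation}
This follows from the Hochschild--Serre spectral sequence, since $X$ is geometrically connected and geometrically simply connected. Note that the target is the cohomology of the projective variety $X$, not of its function field.

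\subsection{First stage}
Enlarging $k_0$, we assume that it contains $\mu_p$. Write $(f)$ for the Kummer class of $f$. Over the rational function field $k_0(z_1,z_2)$ define $\chi$ by
\[
a=(1-z_1),\qquad b=(z_1),\qquad c=(z_2),\qquad d=(1-z_2).
\]
These classes are linearly independent, so $\chi$ is surjective, and it stays surjective over every regular extension. The Steinberg relation gives $a\cup b=c\cup d=0$, while $b\cup c\ne0$. Let $Y$ be the Severi--Brauer variety of the degree $p$ symbol algebra $(z_1,z_2)$. With new variables $t_1,t_2,t_3$, put
\[
K=k_0(z_1,z_2)(Y),\qquad k=K(t_1,t_2,t_3).
\]
Over $K$ we have $a\cup b=b\cup c=c\cup d=0$. Apart from the extra variables, the following is the example proving \cite[Theorem 1.3]{MS2}.

\begin{lemma}\label{stage1}
The class $o(k)\in H^2(k,W)$ is nonzero.
\end{lemma}

\begin{proof}
Let $Y_1$ be the base change of $Y$ to $k_1=k_0(z_1,z_2,t_1,t_2,t_3)$. Its function field is $k$. If $o(k)=0$, then $\chi$ lifts to $U/U^3$ over $k$. Apply Lemma \ref{ram} on $Y_1$, followed by the $A$-invariant map $w\mapsto w_{24}$. This gives
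\[
\pm\, b\cup c=\sum_D (w_D)_{24}\,c_1\bigl(\Nm\cO(D')\bigr)\quad\text{in }H^2(Y_1,\F_p).
\]
If $(w_D)_{24}\ne0$, the stabilizer of $w_D$ has index $p^2$ by \eqref{act4}. The norm is then taken along a constant field extension of degree divisible by $p^2$, so its geometric degree is divisible by $p^2$. Since $\Pic Y_1=p\Z$, this norm lies in $p\Pic Y_1$.

Thus $b\cup c=0$ in $H^2(Y_1,\F_p)$. This contradicts \eqref{inj}, because $b\cup c\neq0$ over $k_1$.
\end{proof}

\subsection{Second stage}
Over $K$ choose $1$-cochains $\omega_{13},\omega_{24},\omega_{35}$ with coboundaries $-a\cup b$, $-b\cup c$, $-c\cup d$. Over $k$ add to them the cocycles $(t_1),(t_2),(t_3)$ respectively. The resulting cochains form the second superdiagonal of a lift of $\chi$ to $U/U^2$. The obstructions to filling in the entries $(1,4)$ and $(2,5)$ of this lift are
\begin{align*}
\theta_1&=[a\cup\omega_{24}+\omega_{13}\cup c]+a\cup(t_2)+(t_1)\cup c,\\
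\theta_2&=[b\cup\omega_{35}+\omega_{24}\cup d]+b\cup(t_3)+(t_2)\cup d.
\end{align*}
They lie in $H^2(k,\F_p)=\Br(k)[p]$, and the classes in square brackets come from $K$. Let $X_i$ be a Severi--Brauer variety over $k$ of positive dimension with class $\theta_i$. Put
\[
X=X_1\times X_2,\qquad F=k(X).
\]
Both obstructions vanish over $F$, so $\chi$ lifts to $\overline U$. Thus \emph{$\ang{a,b,c,d}$ is defined over $F$.}

\begin{lemma}\label{stage2}
We have $\cN(X)=0$.
\end{lemma}

\begin{proof}
Let $H=H(w)$, and let $k_H=K_H(t_1,t_2,t_3)$ be the extension of $k$ corresponding to $\chi^{-1}(H)$. Suppose that $n_1\theta_1+n_2\theta_2=0$ over $k_H$. The residues along $t_1=0$, $t_2=0$ and $t_3=0$ show that $n_1c$, $n_1a-n_2d$ and $n_2b$ vanish on $H$. By Lemma \ref{adm}(2), $n_1\equiv n_2\equiv0\pmod p$.

Now \eqref{pic} gives $\Pic X_H=p\Z^2=\Pic X$. So every $\cL\in\Pic X_H$ is the pullback of some $\cL_0\in\Pic X$. By the projection formula and Lemma \ref{adm}(1),
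\[
\{H,w,\cL\}=\Bigl(\sum_{m\in A/H}m\cdot w\Bigr)\cup c_1(\cL_0)=0.\qedhere
\]
\end{proof}

By Lemma \ref{stage1} and \eqref{inj} we have $o(X)\neq0$, so $o(X)\notin\cN(X)$. By Proposition \ref{obstr}, \emph{$\ang{a,b,c,d}$ does not vanish over $F$.} This proves Theorem \ref{A}. \qed

\section{Surfaces: proof of Theorem \ref{B}}

We use two Lefschetz theorems over $\C$.

\begin{enumerate}
\item[(L1)] (Goresky--MacPherson \cite[Part II, \S1.2]{GM}.) Let $Z\subset\mathbb P^N$ be smooth, connected and locally closed, and let $Z'$ be a general hyperplane section. Then the pair $(Z,Z')$ is $(\dim Z-1)$-connected.
\item[(L2)] (Ravindra--Srinivas \cite{RS1,RS2}.) Let $V$ be a normal projective variety with $\dim V\geq3$, and let $f\colon V\to\mathbb P^N$ be finite. If $\dim V=3$, assume that $(f_*K_V)(1)$ is globally generated. Let $V'$ be the preimage of a very general hyperplane. Then $\Cl V\to\Cl V'$ is an isomorphism.
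\end{enumerate}

Call a smooth quasi-projective complex variety $Z$ with a surjection $\chi\colon\pi_1(Z)\to A$ \emph{obstructed} if $\chi$ lifts to $\overline U$ on a dense open subset and $o(Z)\notin\cN(Z)$. By Proposition \ref{obstr} it suffices to find an obstructed surface.

Take $k_0=\C$ in Section \ref{sec:odd}. Spread $X$ out to a smooth projective family $Z$ over a smooth affine model of $k$ on which $\chi$ is unramified. Restriction to the generic fibre sends $\cN(Z)$ into $\cN(X)=0$, and it sends $o(Z)$ to $o(X)\ne0$. So $Z$ is obstructed.

Now let $Z$ be any obstructed variety of dimension at least $3$. Choose a normal projective compactification $\overline Z\subset\mathbb P^N$. For each $H\subset A$ let $\overline Z_H$ be the normalization of $\overline Z$ in $Z_H$. After a Veronese re-embedding, (L2) applies to all of the finitely many maps $\overline Z_H\to\mathbb P^N$.

Let $Z'$ be a very general hyperplane section of $Z$. It is smooth, and it meets the open set on which $\chi$ lifts to $\overline U$. By (L1), $Z'$ is connected, $\chi$ is surjective on $\pi_1(Z')$, and $H^2(Z,W)\to H^2(Z',W)$ is injective. Every divisor on $Z'_H$ extends to its closure in $\overline Z_H$, so by (L2) each map $\Pic Z_H\to\Pic Z'_H$ is surjective. Hence $\cN(Z)$ surjects onto $\cN(Z')$, and therefore $o(Z')\notin\cN(Z')$. So $Z'$ is obstructed. Repeating this step gives an obstructed surface. \qed

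\section{The prime two: proof of Theorem \ref{C}}

Now $p=2$ and $n=5$, and the ground field is $\C$. We identify \'etale cohomology with finite coefficients with singular cohomology. A mod $2$ class is called \emph{integral} if it is the reduction of a class with coefficients in $\Z$. Put $G=\overline U$ and
\[
\alpha=u_{12},\quad\beta=u_{23},\quad\sigma=u_{34},\quad\delta=u_{45},\quad\epsilon=u_{56}.
\]
Their images in $A$ form the basis dual to $a,b,c,d,e$. For $\mu,\nu\in\{0,1\}$ define subgroups of $A$ by
\[
A'=\{c=0\},\qquad A_{\mu\nu}=\{c=0,\ d=\mu a,\ b=\nu e\}.
\]
Formula \eqref{actW} now reads
\begin{equation}\label{act5}
m\cdot w=w+(aw_{24}+cw_{13})E_{14}+(bw_{35}+dw_{24})E_{25}+(cw_{46}+ew_{35})E_{36}.
\end{equation}

\subsection{The field}
Let $N$ be the span of
\[
E_{13},\ E_{14},\ E_{15},\ E_{25},\ E_{26},\ E_{36},\ E_{46}
\]
in the algebra of upper triangular matrices modulo $E_{16}$. It is an ideal of square zero, so $1+N$ is an abelian normal subgroup of $G$.

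Let $P$ be the free abelian group on symbols $[x]$ for $x\in N$, with $G$ permuting the symbols by conjugation. Let $v\mapsto\bar v$ be the homomorphism $P\to N$ sending $[x]$ to $x$, and let $L$ be its kernel. Then $S=(P\otimes\C)/L$ is an algebraic torus with cocharacter lattice $L$. Write $\exp\colon P\otimes\C\to S$ for the projection. Let $\cG$ be the quotient of $S\rtimes G$ obtained by identifying
\[
\exp v=1+\bar v\qquad(v\in P).
\]
Thus $\cG=S\cdot G$ and $S\cap G=1+N$. The map $G\to A$ extends to $\cG$, trivially on $S$. For $H\subset A$ let $G_H\subset G$ and $\cG_H\subset\cG$ be the preimages of $H$.

As in \cite[\S1]{To}, choose a representation of $\cG$ with an invariant open subset $V$, whose complement has codimension at least $5$, such that $V\to X=V/\cG$ is a $\cG$-torsor over a smooth quasi-projective variety. Let $\chi\colon\pi_1(X)\to A$ classify the induced $A$-torsor, and put
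\[
F=\C(X).
\]
Then $X_H=V/\cG_H$, and $\Pic X_H$ is the character group of $\cG_H$. In degrees at most $6$ the cohomology of $X_H$ is that of the classifying space $\B\cG_H$.

\begin{lemma}\label{defined}
The Massey product $\ang{a,b,c,d,e}$ is defined over $F$.
\end{lemma}

\begin{proof}
We have $\cG/G=S/(1+N)=P\otimes\C^\times$, and $\cG$ acts on this variety by scaling and permuting the coordinates. So $\cG/G$ is a dense open subset of a linear representation of $\cG$. By Hilbert's Theorem 90, its twist by the generic fibre of $V\to X$ is a dense open subset of an affine space over $F$. It therefore has an $F$-point. Such a point reduces the generic torsor to $G$, and this lifts $\chi$ to $G$.
\end{proof}

We will often use the following formula for the action of $m\in G_{A'}$ on $x\in N$:
\begin{equation}\label{actN}
m\cdot x=x+(ax_{25}+m_{35}x_{13}+dx_{14})E_{15}+(ex_{25}+m_{24}x_{46}+bx_{36})E_{26}.
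\end{equation}
Also $\sigma\cdot x=x+x_{13}E_{14}+x_{46}E_{36}$. Put
\[
g=E_{13}+E_{25}+E_{46},\qquad v_0=[g]-[E_{13}]-[E_{46}],\qquad\gamma=v_0+\sigma v_0 .
\]
Then $\exp v_0=u_{25}$ and $\gamma\in L$. Formula \eqref{actN} shows:
\begin{equation}\label{orbits}
\parbox{0.82\textwidth}{each of $g$, $E_{13}$, $E_{46}$, $\sigma g$, $\sigma E_{13}$, $\sigma E_{46}$ has the same orbit under $G_{A'}$ as under the subgroup $\ang{u_{24},u_{35}}$, which lies in every $G_H$.}
\end{equation}

For a character $\lambda$ of $\cG_H$, define a linear form $\ang{\lambda,\cdot}$ on $P\otimes\C$ by $\lambda(\exp v)=\mathrm e^{2\pi i\ang{\lambda,v}}$. It is $G_H$-invariant, and it takes values in $\Z$ on $L$ and in $\frac12\Z$ on $P$. If $v\in P$ and $1+\bar v$ is a commutator in $G_H$, then $\ang{\lambda,v}\in\Z$.

We will show that a lift of $\chi$ to $U$ produces a divisor on $X_{A'}$ whose class $\lambda$ has $\ang{\lambda,\gamma}$ odd (Proposition \ref{force}). The representation induced on that divisor will then imply that $\ang{\lambda,\gamma}$ is even (Propositions \ref{second} and \ref{even}).

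\subsection{A divisor that must occur}
For $\kappa\in\F_2$ let $Z_\kappa$ be the centralizer in $U$ of the matrix $g+\kappa E_{36}$. Matrix multiplication gives
\begin{equation}\label{Z}
Z_\kappa=\{m\in U:\ c=0,\ \ m_{35}=a,\ \ m_{24}=e+\kappa b,\ \ m_{36}=m_{14}+\kappa m_{13}\}.
\end{equation}
The last equation comes from the $(1,6)$ entry, so it would be absent in $\overline U$.

\begin{proposition}\label{force}
Suppose that $\chi$ lifts to $\rho\colon\Pi_F\to U$. Then there are $\kappa\in\F_2$ and a prime divisor $D'\subset X_{A'}$, with class $\lambda\in\Pic X_{A'}$, such that $\ang{\lambda,\gamma}$ is odd and $\chi$ lifts to $Z_\kappa$ over $\C(D')$.
\end{proposition}

\begin{proof}
\emph{Step 1: a linear form on $H^2(X,W)$.}
The group $H^2(X,W)=H^2(\B\cG,W)$ classifies extensions of Lie groups $1\to W\to\cE\to\cG\to1$ inducing the given action on $W$; see \cite{Wi}. Given $\cE$, choose lifts $\tilde\beta,\tilde\sigma,\tilde\delta$ of $\beta,\sigma,\delta$. Let $\exp_\cE\colon P\otimes\C\to\cE$ be the continuous homomorphism lifting $\exp$. Since $[[\beta,\sigma],\delta]=[u_{24},\delta]=u_{25}=\exp v_0$, we have
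\[
[[\tilde\beta,\tilde\sigma],\tilde\delta]\cdot\exp_\cE(-v_0)\in W .
\]
Let $\tau(\cE)\in\F_2$ be the $(2,5)$ coordinate of this element.

Changing $\tilde\beta$ or $\tilde\sigma$ changes $[\tilde\beta,\tilde\sigma]$ by an element of $\ang{E_{14},E_{25},E_{36}}$, which is central in $\cE$. Changing $\tilde\delta$ has no effect, because $[\tilde\beta,\tilde\sigma]$ centralizes $W$. So $\tau$ is well defined. It is additive under Baer sums.

The class $o(X)$ corresponds to $\cE=\cG\times_A(U/U^3)$. There $\exp_\cE$ has trivial second component, so $\tau(o(X))=1$. By Lemma \ref{ram} there is a ramified divisor $D$ with
\[
\tau\{H,w,\lambda\}=1,\qquad\text{where } H=H_D,\quad w=w_D,\quad \lambda=\cO(D').
\]

\emph{Step 2: a formula for $\tau\{H,w,\lambda\}$.}
Put $J=A/H$. The representation induced from $\lambda$ gives a homomorphism $\cG\to\mathbb M=(\C^\times)^J\rtimes A$. On the kernel $\cG_0$ of $\cG\to A$, its coordinates are the conjugates $\lambda_j$ of $\lambda$, for $j\in J$. Squaring the coordinates is a surjective endomorphism of $\mathbb M$ with kernel $\F_2^J$. By Shapiro's lemma, $\{H,w,\lambda\}$ is obtained by pulling this extension back to $\cG$ and pushing it out along the map $\F_2^J\to W$, $j\mapsto j\cdot w$.

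Take $\tilde\beta,\tilde\sigma$ in the pulled back extension. Their commutator has coordinates $y_j\in\C^\times$ with $y_j^2=\lambda_j(u_{24})$. Also $\prod_jy_j=1$, because the product of the coordinates is a character of $\mathbb M$. With $J_1=\{j:(j\cdot w)_{25}=1\}$, we obtain
\begin{equation}\label{tau}
(-1)^{\tau\{H,w,\lambda\}}=Q\cdot\mathrm e^{-\pi i\Sigma},\qquad
Q=\prod_{j\in J_1}\frac{y_j}{y_{\delta j}},\qquad \Sigma=\sum_{j\in J_1}\ang{\lambda_j,v_0}.
\end{equation}
Note also that if a subset $J_2\subset J$ is stable under $H'\subset A$, then $\Lambda=\prod_{j\in J_2}\lambda_j$ extends from $\cG_0$ to a character of $\cG_{H'}$. The extension is the product of the coordinates indexed by $J_2$.

\emph{Step 3: $w_{24}=0$.}
Suppose that $w_{24}=1$. By \eqref{act5}, $\delta J_1=J\setminus J_1$, so $Q=\prod_{j\in J_1}\lambda_j(u_{24})$. Put $J_2=\{j\in J_1:(j\cdot w)_{14}=1\}$. Then $J_1=J_2\sqcup\alpha J_2$, and $J_2$ is stable under $\alpha^{w_{13}}\sigma$ and $\beta\delta^{w_{35}}$. So the corresponding character $\Lambda$ kills
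\[
[\alpha^{w_{13}}\sigma,u_{13}]=u_{14}\qquad\text{and}\qquad[\beta\delta^{w_{35}},u_{35}]=u_{25}.
\]
Hence $Q=\Lambda(u_{24})\Lambda(\alpha u_{24}\alpha^{-1})=\Lambda(u_{14})=1$. By \eqref{orbits}, $\Sigma=2\ang{\Lambda,v_0}\in2\Z$. This gives $\tau=0$, a contradiction.

So $w_{24}=0$. Then $\delta J_1=J_1$ and $Q=1$, and $\Sigma$ must be odd.

\emph{Step 4: $w_{35}=0$.}
Suppose that $w_{35}=1$, and put $J_2=\{j\in J_1:(j\cdot w)_{36}=1\}$. Then $J_1=J_2\sqcup\epsilon J_2$, and $J_2$ is stable under $\delta$. So $\Lambda$ kills $[u_{24},\delta]=u_{25}$. Again $\Sigma=2\ang{\Lambda,v_0}$ is even, a contradiction.

\emph{Step 5: the remaining coordinates.}
The coordinate $(j\cdot w)_{25}$ is now independent of $j$. Since $\Sigma\ne0$, we have $w_{25}=1$ and $J_1=J$. Choose $1+x\in\rho(I_D)$ above $w$. By \eqref{central}, $x$ commutes with every $m\in\rho(\Pi_D)$. The entries $(1,4)$, $(3,6)$, $(1,5)$, $(2,6)$ of $mx=xm$ give
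\begin{equation}\label{comm}
cw_{13}=cw_{46}=0,\qquad a=m_{35}w_{13}+dw_{14},\qquad e=m_{24}w_{46}+bw_{36}.
\end{equation}

Suppose that $w_{13}=w_{46}=0$. Then $A$ fixes $w$. By \eqref{enlarge} we may replace $H$ by the larger group $\{a=dw_{14},\ e=bw_{36}\}$, and $\lambda$ by its norm. This group has coset representatives $1,\alpha,\epsilon,\alpha\epsilon$. By \eqref{orbits}, formula \eqref{tau} then has $\Sigma=4\ang{\lambda,v_0}\in2\Z$, a contradiction.

Therefore \eqref{comm} gives $H\subset A'$, and \eqref{orbits} gives $\Sigma=[A':H]\ang{\lambda,\gamma}$. Since $\gamma\in L$ and $\Sigma$ is odd, it follows that $H=A'$ and that $\ang{\lambda,\gamma}$ is odd. In particular $a,b,d,e$ are independent on $H$, so \eqref{comm} forces $w_{13}=w_{46}=1$.

Conjugating $\rho$ by an element of $U$ does not change $\chi$. Conjugating by $\sigma$, $u_{35}$ and $u_{24}$ as needed, we arrange successively that $x_{14}=0$, $x_{15}=0$ and $x_{26}=0$. Then $x\equiv g+\kappa E_{36}$ modulo $E_{16}$ for some $\kappa$, so $\rho(\Pi_D)\subset Z_\kappa$. Finally, $\C(D')=\C(D)$, and the surjection $\Pi_D\to\Pi_{\C(D)}$ has a section, given by a compatible system of roots of a uniformizer. Composing $\rho$ with this section gives the required lift.
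\end{proof}

\subsection{Ramification on the divisor}

\begin{proposition}\label{second}
Let $D'\subset X_{A'}$ be a prime divisor with class $\lambda$, and suppose that $\chi$ lifts to $Z_\kappa$ over $\C(D')$.
\begin{enumerate}
\item If $\kappa=1$, then $c_1(\lambda)\,bd\in H^4(\B\cG_{A'},\F_2)$ is integral.
\item If $\kappa=0$, there are classes $\Delta_{\mu\nu}\in H^4(\B\cG_{A_{\mu\nu}},\Z)$ such that
\[
c_1(\lambda)\,ae=\sum_{\mu,\nu}\cor\Delta_{\mu\nu}\quad\text{in }H^4(\B\cG_{A'},\F_2),
\]
and such that $\Delta_{00}\,ae\in H^6(\B\cG_{A_{00}},\F_2)$ is integral.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y\to D'$ be a resolution of singularities, and let $\iota\colon Y\to X_{A'}$ be the resulting proper map. Its Gysin map satisfies $\iota_*1=c_1(\lambda)$.

(1) By \eqref{Z}, the cochain $m_{25}$ on $Z_1$ has coboundary $b\cup a+(e+b)\cup d$. The classes $ab$ and $de$ vanish on $U$. Hence $bd=0$ over $\C(Y)$. By Lemma \ref{ram}, $bd\in H^2(Y,\F_2)$ is a sum of divisor classes, so it is integral. Now apply $\iota_*$.

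(2) On $Z_0$ we have $(mm')_{14}=m_{14}+m'_{14}+a(m)e(m')$. Thus $Z_0$ maps to the central extension of $A'$ by $\F_2$ with class $ae$. Apply Lemma \ref{ram} to this extension on $Y$.

At a ramified divisor of $Y$, the image of inertia in $Z_0$ contains an element $1+y\in U^1$ with $y_{14}=1$. By \eqref{Z}, $y_{24}=y_{35}=0$ and $y_{36}=1$. Every $m\in Z_0$ in the image of the decomposition group commutes with $y$. The entries $(1,5)$ and $(2,6)$ of $my=ym$ give
\[
d=(y_{13}+y_{25})\,a,\qquad b=(y_{25}+y_{46})\,e .
\]
So the decomposition group maps into one of the groups $A_{\mu\nu}$.

By \eqref{enlarge}, $ae\in H^2(Y,\F_2)$ is therefore the reduction of $\sum\cor\eta_{\mu\nu}$ for some classes $\eta_{\mu\nu}\in H^2(Y\times_{X_{A'}}X_{A_{\mu\nu}},\Z)$. Let $\Delta_{\mu\nu}$ be the Gysin image of $\eta_{\mu\nu}$ in $X_{A_{\mu\nu}}$. The projection formula gives the stated identity. It also gives the last assertion, since $ae$ is integral on $Y$.
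\end{proof}

\subsection{Evaluating classes on tori}
It remains to do a calculation in the cohomology of $\B\cG_{A'}$.

A class $\Delta\in H^4(\B\cG_H,\Z)$ restricts to an element of $H^4(\B S,\Z)$, that is, to an integer-valued quadratic form $q$ on $L$. Write
\[
\Delta(u,v)=q(u+v)-q(u)-q(v),
\]
and extend this to a $\mathbb Q$-valued symmetric bilinear form on $P$. It is $G_H$-invariant. It is integer-valued on $L\times L$, and $\Delta(u,u)$ is even for $u\in L$. For $H\subset A'$, the corestriction to $\cG_{A'}$ satisfies
\begin{equation}\label{corform}
(\cor\Delta)(u,v)=\sum_{z\in A'/H}\Delta(zu,zv).
\end{equation}

A \emph{block} in $G_H$ is a triple $(m,m';v)$ with $m,m'\in G_H$, $v\in P$ and $[m,m']=\exp v$. For example, $(1,1;v)$ is a block for every $v\in L$. Given a block, let $K\subset\cG_H$ be the compact group topologically generated by $m$, $m'$ and $\exp(\R v)$. On a real $2$-torus $T$ with a disc removed, take the flat $K$-bundle with holonomies $m,m'$. Its boundary holonomy is $\exp v$. So it extends over the disc, with a connection of curvature $v\,\omega$, where $\omega$ is a $2$-form supported in the disc. We orient $T$ so that $\int_T\omega=1$. For linear forms $f,f'$ on $A$ we have
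\[
\int_Tff'=f(m)f'(m')+f(m')f'(m)\in\F_2 .
\]

Two blocks \emph{commute} if the two group elements of each commute with those of the other and fix the vector of the other. Their groups $K$ then commute. So pairwise commuting blocks $(m_i,m_i';v_i)$, for $1\le i\le r$, give a map
\[
T_1\times\dots\times T_r\to\B(K_1\times\dots\times K_r)\to\B\cG_H .
\]
We write $\int$ for evaluation on the fundamental class of this product.

\begin{lemma}\label{tori}
Let $\Delta\in H^4(\B\cG_H,\Z)$ and $\xi\in H^2(\B\cG_H,\F_2)$, and let $\lambda$ be a character of $\cG_H$.
\begin{enumerate}
\item For two commuting blocks, $\int\Delta=\Delta(v_1,v_2)$. In particular this number is an integer. Moreover
\[
\int c_1(\lambda)\,\xi=\ang{\lambda,v_1}\int_{T_2}\xi+\ang{\lambda,v_2}\int_{T_1}\xi\quad\text{in }\F_2.
\]
\item For three pairwise commuting blocks with $v_3=0$, every integral class of degree $6$ evaluates to zero, and $\int\Delta\,\xi=\Delta(v_1,v_2)\int_{T_3}\xi$ in $\F_2$.
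\end{enumerate}
\end{lemma}

\begin{proof}
The product connection has curvature $\sum v_i\omega_i$. By Chern--Weil theory, $c_1(\lambda)$ pulls back to $\sum\ang{\lambda,v_i}[\omega_i]$, and $\Delta$ pulls back to $\sum_{i<j}\Delta(v_i,v_j)[\omega_i][\omega_j]$. In (2), every cubic polynomial in the curvature is zero. The cohomology of a torus is torsion free, so these statements hold with coefficients in $\Z$. The formulas follow.
\end{proof}

\begin{proposition}\label{even}
Let $\lambda$ be a character of $\cG_{A'}$ that satisfies the conclusion of Proposition \ref{second}(1) or of Proposition \ref{second}(2). Then $\ang{\lambda,\gamma}$ is even.
\end{proposition}

\begin{proof}
Throughout, the assertions that a group element fixes a vector follow from \eqref{actN}.

\emph{Case (1).} Put $\ell=v_0-[E_{25}]\in L$. The blocks $(1,1;\ell)$ and $(\beta,\delta;0)$ commute. By Lemma \ref{tori}(1), integral classes of degree $4$ evaluate to zero on them, while $c_1(\lambda)bd$ evaluates to $\ang{\lambda,\ell}$. So $\ang{\lambda,\ell}$ is even. Conjugating both blocks by $\sigma$ shows that $\ang{\lambda,\sigma\ell}$ is even. Also $\ang{\lambda,[E_{25}]}\in\Z$, because $u_{25}=[u_{24},\delta]$. The claim follows, since $\gamma=\ell+\sigma\ell+2[E_{25}]$.

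\emph{Case (2), Step 1: a formula for $\ang{\lambda,\gamma}$.} Put $\Delta=\sum\cor\Delta_{\mu\nu}$ and
\begin{gather*}
s_0=[g]+[\sigma g],\qquad s_1=[E_{13}]+[E_{13}+E_{14}],\qquad s_2=[E_{46}]+[E_{46}+E_{36}],\\
r_1=[E_{14}],\qquad r_2=[E_{36}].
\end{gather*}
Then $\gamma=s_0-s_1-s_2$, and
\[
\bar s_1=\bar r_1=E_{14},\qquad \bar s_2=\bar r_2=E_{36},\qquad \bar s_0=E_{14}+E_{36}.
\]
We have $[\alpha u_{35},u_{24}\epsilon]=1+E_{14}+E_{36}$. Each row of the following table lists two commuting blocks in $G_{A'}$. The last column is the congruence of integers modulo $2$ obtained by evaluating $\Delta=c_1(\lambda)ae$ on them.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
(1,1;s_0-r_1-r_2)&(\alpha u_{35},u_{24}\epsilon;s_1+s_2)&\Delta(s_0-r_1-r_2,s_1+s_2)\equiv\ang{\lambda,s_0-r_1-r_2}\\
(1,1;s_i-r_i),\ i=1,2&(\alpha,\epsilon;0)&0\equiv\ang{\lambda,s_i-r_i}\\
(\alpha,u_{24};r_1)&(u_{35},\epsilon;r_2)&\Delta(r_1,r_2)\equiv0\\
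(1,1;s_1+r_1)&(1,1;s_2+r_2)&\Delta(s_1+r_1,s_2+r_2)\equiv0
\end{array}
\]
Add the first and fourth rows, and subtract the third row and both instances of the second. This gives
\begin{equation}\label{Theta}
\ang{\lambda,\gamma}\equiv\Theta(\Delta):=\Delta(s_0-r_1,s_1)+\Delta(s_0-r_2,s_2)+\Delta(s_1,s_2)\pmod2 .
\end{equation}
Since $\Theta$ is additive, it suffices to show that $\Theta(\cor\Delta_{\mu\nu})\in2\Z$ for each $\mu,\nu$. Fix $\mu,\nu$, and write $H=A_{\mu\nu}$ and $\Delta'=\Delta_{\mu\nu}$. The group $G_H$ contains $\alpha\delta^\mu$, $\epsilon\beta^\nu$ and the image of $U^1$.

\emph{Step 2: expanding the corestriction.} Put
\[
C_1=s_1+u_{35}s_1,\qquad C_2=s_2+u_{24}s_2 .
\]
These vectors lie in $L$ and are fixed by $G_{A'}$. The element $\alpha u_{35}$ fixes $s_0-r_1$ and $s_2$, and sends $s_1$ to $u_{35}s_1$. Likewise $u_{24}\epsilon$ fixes $s_0-r_2$ and $s_1$, and sends $s_2$ to $u_{24}s_2$. So every $G_{A'}$-invariant symmetric bilinear form $\Phi$ satisfies
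\[
\Theta(\Phi)=\tfrac12\Phi(s_0-r_1,C_1)+\tfrac12\Phi(s_0-r_2,C_2)+\tfrac14\Phi(C_1,C_2).
\]
Let $\phi_i=\Delta'(\,\cdot\,,C_i)$. This is a $G_H$-invariant linear form on $P$, with integer values on $L$. Apply \eqref{corform} with the coset representatives $1,\beta,\delta,\beta\delta$, and use \eqref{orbits}. We get
\begin{equation}\label{five}
\Theta(\cor\Delta')=2\phi_1(s_0)+2\phi_2(s_0)+\Delta'(C_1,C_2)-\phi_1(r_1+\delta r_1)-\phi_2(r_2+\beta r_2).
\end{equation}
We show that each of the five terms is an even integer.

\emph{Step 3: the first three terms.} Define homomorphisms $\psi_i\colon N\to\frac12\Z/\Z$ by $\psi_i(\bar v)=\phi_i(v)$. If $x\in N$ and $1+x=[m,m']$ with $m,m'\in G_H$, then $\psi_i(x)=0$. This follows from Lemma \ref{tori}(1) for the blocks $(m,m';[x])$ and $(1,1;C_i)$. We apply it to the commutators
\begin{gather*}
[u_{13},u_{35}]=u_{15},\qquad[\alpha\delta^\mu,u_{24}]=1+E_{14}+\mu(E_{25}+E_{15}),\\
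[u_{24},u_{46}]=u_{26},\qquad[\epsilon\beta^\nu,u_{35}]=1+E_{36}+\nu(E_{25}+E_{26}),
\end{gather*}
and obtain
\begin{equation}\label{psi}
\psi_i(E_{14})=\mu\,\psi_i(E_{25}),\qquad\psi_i(E_{36})=\nu\,\psi_i(E_{25}).
\end{equation}
By invariance, $\Delta'(C_i,C_j)=2\phi_j(s_i)$ for $i,j\in\{1,2\}$. Since $\Delta'(C_i,C_i)$ is even, $\psi_1(E_{14})=\psi_2(E_{36})=0$. Since $\Delta'$ is symmetric,
\[
\psi_1(E_{36})=\psi_2(E_{14})=\tfrac12\Delta'(C_1,C_2)\bmod\Z .
\]
By \eqref{psi}, this common value is zero if $\mu=0$ or $\nu=0$. If $\mu=\nu=1$, it equals $\psi_1(E_{14})=0$.

So both $\psi_i$ vanish on $E_{14}$ and $E_{36}$. Hence the first three terms of \eqref{five} are even, and $\phi_i(r_i)\in\Z$.

\emph{Step 4: the last two terms.} The reflection $E_{ij}\mapsto E_{7-j,7-i}$ exchanges the roles of these terms, and of $\mu$ and $\nu$. So we treat only $\phi_1(r_1+\delta r_1)$.

If $\mu=1$, then $\delta r_1=\alpha\delta r_1$ with $\alpha\delta\in G_H$. The term is then $2\phi_1(r_1)$, which is even.

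Let $\mu=0$, so that $\alpha\in G_H$. The vector
\[
\ell'=r_1+\delta r_1+[E_{13}]+[E_{13}+E_{15}]
\]
lies in $L$ and is fixed by $\alpha$, $u_{24}$ and $u_{35}$. The commuting blocks $(1,1;\ell')$ and $(\alpha,u_{24};s_1)$ show that $\Delta'(\ell',s_1)\in\Z$. Therefore
\[
\phi_1(r_1+\delta r_1)+2\phi_1([E_{13}])=\phi_1(\ell')=2\Delta'(\ell',s_1)\in2\Z .
\]
It remains to show that $\psi_1(E_{13})=0$.

If $\nu=1$, this holds because $u_{13}=[\alpha,\epsilon\beta]$. If $\nu=0$, then $\Delta'=\Delta_{00}$, and we use the three commuting blocks
\[
(1,1;2[E_{13}]),\qquad(1,1;C_1),\qquad(\alpha,\epsilon;0)
\]
in $G_{A_{00}}$. Since $\Delta_{00}\,ae$ is integral, Lemma \ref{tori}(2) shows that $\Delta'(2[E_{13}],C_1)=2\phi_1([E_{13}])$ is even. So $\psi_1(E_{13})=0$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{defined}, $\ang{a,b,c,d,e}$ is defined over $F=\C(X)$. Suppose that it vanishes. Then $\chi$ lifts to $U$, and Proposition \ref{force} gives a divisor $D'\subset X_{A'}$ whose class $\lambda$ has $\ang{\lambda,\gamma}$ odd. By Propositions \ref{second} and \ref{even}, $\ang{\lambda,\gamma}$ is even. This is a contradiction.
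\end{proof}

\end{document}
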